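\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}

\title{Stretched curves and polyhedra of quadratic genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct triangular embeddings of dense graphs that can be realized in $\mathbb{R}^3$ with flat faces and no self-intersections. In particular, we find polyhedra with $n$ vertices and genus $n^2/24-O(n)$, asymptotically half of the Heawood bound. This improves on the genus of order $n\log n$ obtained by McMullen, Schulz, and Wills in 1983 and determines the order of growth of the largest possible genus. Every genus $g$ is attained with at most $6\sqrt{g}+9$ vertices. In addition, we show that the maximum number of pairwise almost disjoint triangles on $n$ points in $\mathbb{R}^3$ is $n^2/6-O(n)$, answering a question of Kalai.
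\end{abstract}

\section{Introduction}

A triangulated orientable surface with $n$ vertices has genus at most $(n-3)(n-4)/12$. This is the Heawood bound, and the Map Color Theorem~\cite{Ringel} shows that it is attained whenever it is an integer. The method behind that theorem, the theory of current graphs, produces triangular embeddings of many other dense graphs. Jungerman and Ringel~\cite{JR} used it to find the fewest vertices needed for each orientable surface, and Sun~\cite{Sun} applied it to octahedral graphs and complements of Hamiltonian cycles. All of these embeddings are given as rotation systems. We ask how dense a triangular embedding can be if it has to be built in $\mathbb{R}^3$, with straight edges and flat faces that do not pass through one another. We call such a surface a \emph{polyhedron}.

Cs\'asz\'ar~\cite{Csaszar} realized the embedding of $K_7$ in the torus as a polyhedron. The next complete graph with an orientable triangular embedding is $K_{12}$. Bokowski and Guedes de Oliveira~\cite{BG} showed that one of its embeddings is not realizable, and Schewe~\cite{Schewe} showed that none of them is. For large $n$, McMullen, Schulz, and Wills~\cite{MSW} constructed polyhedra whose genus is of order $n\log n$. Their surfaces were later recovered and generalized by projecting from high-dimensional polytopes~\cite{Ziegler,RZ}, but as far as we know, no faster growth rate has been obtained. The gap between $n\log n$ and $n^2$ is the central problem of Ziegler's survey~\cite{Ziegler}.

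We show that the truth is quadratic. Theorem~\ref{thm-all} gives a polyhedron of every genus $g$ with at most $6\sqrt g+9$ vertices, while the Heawood bound requires more than $\sqrt{12g}$. Theorem~\ref{thm-half} gives polyhedra with $n$ vertices and genus $(n^2-16n+24)/24$ for all $n\equiv 4\pmod{12}$, $n\ge 16$. One of them has 40 vertices and genus 41.

A related question of Kalai drops the requirement that the triangles form a surface. Two triangles in $\mathbb{R}^3$ are \emph{almost disjoint} if they are disjoint or meet only in a common vertex. Let $f(n)$ be the largest number of pairwise almost disjoint triangles on $n$ points. K\'arolyi and Solymosi~\cite{KS} proved that $f(n)=\Omega(n^{3/2})$, leaving open whether $f(n)=o(n^2)$. Theorem~\ref{thm-kalai} shows that the trivial upper bound $n(n-1)/6$ is correct up to a linear term.

All three results come from one family of explicit point sets. The points are labeled by integers, and the orientation of any four of them is decided by adding three of their labels. As a consequence, triangles whose labels have nearly the right sum are not pierced by any segment. Some of the ingredients are old. Triples with a prescribed sum in a cyclic group give the standard solution to the orchard problem~\cite{BGS}, and triples with two consecutive sums give a triangular embedding of $K_{m,m,m}$, a graph whose genus was found in~\cite{RY}. Spreading out coordinates until every determinant is controlled by its leading terms is also a familiar device, see, e.g., Bukh \emph{et al.}~\cite{BMN}. Our contribution is a curve on which the arithmetic and the geometry agree, and a way of closing up the resulting complexes. The proofs are elementary and do not depend on any of the cited results.

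\section{Triangular embeddings in 3-space}

Let $\mathcal T$ be a set of 3-element subsets, called \emph{triangles}, that cover a finite vertex set $V$. An \emph{edge} of $\mathcal T$ is a pair contained in some triangle. The \emph{link} of a vertex $v$ is the graph formed by the pairs $xy$ such that $vxy\in\mathcal T$. If the edges form a connected graph and every link is a single cycle, then $\mathcal T$ is the set of faces of a triangular embedding of that graph in a closed surface. The links are then the rotations of the embedding, up to reversal.

A map $\phi\colon V\to\mathbb{R}^3$ is in \emph{general position} if no four vertices have coplanar images. Such a map \emph{realizes} $\mathcal T$ if
$$\conv\phi(T)\cap\conv\phi(T')=\conv\phi(T\cap T')$$
for all $T,T'\in\mathcal T$. A \emph{polyhedron} is a realization of a triangular embedding. A closed surface in $\mathbb{R}^3$ is orientable, so by Euler's formula, a polyhedron has genus
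\begin{equation}\label{eq-euler}
g=1-\frac{|V|}{2}+\frac{|\mathcal T|}{4}.
\end{equation}

A pair $e\subseteq V$ \emph{pierces} a triple $T\subseteq V$ if $e$ and $T$ are disjoint but the convex hulls of their images meet. Five points in general position satisfy one affine dependence up to scaling, and all of its coefficients are nonzero. Thus $e$ pierces $T$ exactly when the dependence on $e\cup T$ has one sign on $e$ and the opposite sign on $T$. The following criterion is standard.

\begin{proposition}\label{prop-pierce}
If $\phi$ is in general position and no edge of $\mathcal T$ pierces a triangle of $\mathcal T$, then $\phi$ realizes $\mathcal T$.
\end{proposition}
\begin{proof}
Suppose that some point lies in the convex hulls of $\phi(T)$ and $\phi(T')$, but not in that of $\phi(T\cap T')$. Subtracting its two expressions as a convex combination gives a nonzero affine dependence whose positive coefficients lie in $T$ and whose negative coefficients lie in $T'$. Choose such a dependence with minimal support. By general position, the support has at least five points. If it had six, we could add a multiple of a second, linearly independent dependence on those points until some coefficient first vanishes. Hence it has five points, split two and three by sign, and an edge of one triangle pierces the other.
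\end{proof}

As an example, the following rotation system describes a triangular embedding in the torus:
$${\small\begin{array}{rrrrrrrrr}
-4. & 12 & 2 & 10 & 4 & 8 & -3\\
-3. & 12 & -4 & 8 & 3 & 10 & 1\\
-2. & 10 & 2 & 8 & 4 & 6 & -1\\
-1. & 10 & -2 & 6 & 3 & 8 & 1\\
1. & 8 & 2 & 12 & -3 & 10 & -1\\
2. & 8 & -2 & 10 & -4 & 12 & 1\\
3. & 6 & 4 & 10 & -3 & 8 & -1\\
4. & 6 & -2 & 8 & -4 & 10 & 3\\
6. & -2 & 4 & 3 & -1\\
8. & -2 & 2 & 1 & -1 & 3 & -3 & -4 & 4\\
10. & 2 & -2 & -1 & 1 & -3 & 3 & 4 & -4\\
12. & 2 & -4 & -3 & 1
\end{array}}$$
In each face, either the labels add up to 8 or 10, or the two smallest labels are consecutive. The next section explains why faces of these two kinds can be realized together.

\section{Stretched curves}\label{sec-curves}

Let $V$ be a finite set of at least five integers, and let $W=\max V-\min V$. Choose two \emph{thresholds} $L,U\in\mathbb{Z}+\frac12$ with $U-L>W$, and put $K=(50W)^2$. We place the vertices on the \emph{stretched curve}
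$$\phi(t)=\bigl(t,\,X(t),\,Y(t)\bigr),\qquad X(t)=K^{t}+K^{L-2t},\qquad Y(t)=K^{-t}+K^{2t-U}.$$
For $i<j<k<l$ in $V$, let $D(i,j,k,l)$ be the determinant whose rows are $(1,\phi(t))$ for $t=i,j,k,l$, in that order.

\begin{lemma}\label{lem-sign}
The determinant $D(i,j,k,l)$ is positive if $i+k+l>U$ or $i+j+l<L$, and it is negative otherwise. In particular, $\phi$ is in general position.
\end{lemma}
\begin{proof}
Expanding the determinant gives
$$D(i,j,k,l)=\sum_{(p,q)}\sgn(x,y,p,q)\,(y-x)\,X(p)\,Y(q).$$
Here $(p,q)$ runs over the 12 ordered pairs of distinct elements of $\{i,j,k,l\}$, the other two elements are $x<y$, and $\sgn(x,y,p,q)$ is the sign of this reordering of $(i,j,k,l)$. Multiplying out $X(p)Y(q)$ leaves 48 terms of the form $\pm wK^e$, where $1\le w\le W$ and $2e$ is an integer. Since $K^{1/2}=50W$, a term with the largest exponent outweighs all of the terms with smaller exponents combined.

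Sort the terms into four groups according to which summands of $X$ and $Y$ they use. Each group has a unique term with the largest exponent:
$$\begin{array}{cc|ccc}
\text{from }X & \text{from }Y & (p,q) & \text{sign} & \text{exponent}\\ \hline
K^{t} & K^{-t} & (l,i) & - & l-i\\
K^{t} & K^{2t-U} & (k,l) & + & k+2l-U\\
K^{L-2t} & K^{-t} & (i,j) & + & L-2i-j\\
K^{L-2t} & K^{2t-U} & (i,l) & + & L-U+2l-2i
\end{array}$$
Subtracting the first exponent from the other three gives
$$(i+k+l)-U,\qquad L-(i+j+l),\qquad (l-i)-(U-L).$$
The last difference is negative because $U-L>W$. The other two are nonzero because the thresholds are not integers. If either of them is positive, then every term with the largest exponent is positive. Otherwise, the first row of the table is the only term with the largest exponent.
\end{proof}

These signs determine every piercing. Given vertices $t_1<\dots<t_5$, write $s_{abc}=t_a+t_b+t_c$, and let $D_m$ be the determinant of the four vertices other than $t_m$. Note that $s_{134}<s_{135}<s_{145}<s_{245}$.

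\begin{lemma}\label{lem-five}
If $s_{124}>L$, then exactly one pair among $t_1,\dotsc,t_5$ pierces the remaining triple, as follows:
$$\begin{array}{c|c|cc}
\text{position of }U & \text{signs of }D_1,\dotsc,D_5 & \text{triple} & \text{pair}\\ \hline
s_{245}<U & {-}\,{-}\,{-}\,{-}\,{-} & t_1t_3t_5 & t_2t_4\\
s_{145}<U<s_{245} & {+}\,{-}\,{-}\,{-}\,{-} & t_1t_2t_4 & t_3t_5\\
s_{135}<U<s_{145} & {+}\,{+}\,{+}\,{-}\,{-} & t_1t_3t_4 & t_2t_5\\
s_{134}<U<s_{135} & {+}\,{+}\,{+}\,{+}\,{-} & t_2t_4t_5 & t_1t_3\\
U<s_{134} & {+}\,{+}\,{+}\,{+}\,{+} & t_1t_3t_5 & t_2t_4
\end{array}$$
\end{lemma}
\begin{proof}
For each of the five determinants, the sum $i+j+l$ in Lemma~\ref{lem-sign} is at least $s_{124}$, so it exceeds $L$. For $D_1,\dotsc,D_5$, the sum $i+k+l$ equals $s_{245}$, $s_{145}$, $s_{145}$, $s_{135}$, $s_{134}$, respectively. This gives the second column. By Cramer's rule, the affine dependence among the five points has coefficients $(-1)^mD_m$, which gives the last two columns.
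\end{proof}

We call a triple \emph{free} if no pair of vertices pierces it.

\begin{lemma}\label{lem-free}
Let $T=\{p,q,r\}\subseteq V$, where $p<q<r$, and suppose that $S=p+q+r$ exceeds $L+W$.
\begin{enumerate}
\item[(F1)] If $|S-U|<2$, and $|S-U|<|v-r|$ for every vertex $v\ne r$, then $T$ is free.
\item[(F2)] If no vertex lies between $p$ and $q$, and $p+2r>U$, then $T$ is free.
\item[(F3)] If no vertex lies between $q$ and $r$, and $p+2q>U$, then any pair $x<y$ that pierces $T$ satisfies $x<p<y<q$ and $U-r<x+y<U-q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a pair pierces $T$, and call the five vertices $t_1<\dots<t_5$. The first coordinate of $\phi$ separates $t_1t_2$ from $t_3t_4t_5$, so $T\ne t_3t_4t_5$. Hence $S\le s_{245}$, and $s_{124}=s_{245}-(t_5-t_1)\ge S-W>L$. Thus Lemma~\ref{lem-five} applies, and $T$ is one of the four triples in its table.

Under the hypotheses of (F1), each of them leads to a contradiction:
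\begin{itemize}
\item If $T=t_1t_3t_5$, then $s_{245}\ge S+2>U$ and $s_{134}=S-(r-t_4)<U$. This excludes the first and last rows.
\item If $T=t_1t_2t_4$, then $s_{145}>S+(t_5-r)>U$. This excludes the second row.
\item If $T=t_1t_3t_4$, then $s_{135}=S+(t_5-r)>U$. This excludes the third row.
\item If $T=t_2t_4t_5$, then $s_{135}\le S-2<U$. This excludes the fourth row.
\end{itemize}

For (F2), the only candidate with no vertex between $p$ and $q$ is $t_1t_2t_4$. But then $s_{145}>p+2r>U$, which excludes the second row.

For (F3), the candidates are $t_1t_3t_4$ and $t_2t_4t_5$. The first is excluded because it would give $s_{135}>p+2q>U$. For the second, the piercing pair is $t_1t_3$, and the inequalities $s_{134}<U<s_{135}$ are the stated ones.
\end{proof}

The closed surfaces in the next two sections only make use of the upper threshold. There we specify some $U>3\min V$ and set $L=3\min V-W-\frac12$. Then $U-L>W$, and the hypothesis $S>L+W$ holds for every triple.

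\section{The good news: every genus with few vertices}

By (F1), a pair $p<q$ can be joined to the two vertices on either side of $U-p-q$. The triangles obtained in this way have links that are zigzag paths. We close these paths by using two copies of each zigzag and joining their ends with triangles of type (F2).

\begin{theorem}\label{thm-all}
For all integers $R,C\ge1$ and $0\le g\le(R-1)(C-1)$, there is a polyhedron of genus $g$ with $3(R+C)$ vertices. In particular, for every $g\ge0$, there is a polyhedron of genus $g$ with at most $6\sqrt g+9$ vertices.
\end{theorem}
\begin{proof}
Choose a Ferrers diagram with $R$ rows, $C$ columns, and $R+C-1+g$ cells. Let row $x$ consist of the cells $(x,1),\dotsc,(x,\lambda_x)$ and column $y$ of the cells $(1,y),\dotsc,(\mu_y,y)$. The vertices are the integers
$$a_x^\epsilon=-2x+\epsilon,\qquad b_y^\epsilon=2y-\epsilon,\qquad c_k=4C+2k,$$
where $1\le x\le R$, $1\le y\le C$, $\epsilon\in\{0,1\}$, and $1-C\le k\le R$. There are $3(R+C)$ of them. The triangles are
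\begin{itemize}
\item $a_x^\epsilon b_y^\epsilon c_{x-y}$ and $a_x^\epsilon b_y^\epsilon c_{x-y+1}$, for each cell $(x,y)$ and each $\epsilon$,
\item the \emph{caps} $a_x^0a_x^1c_x$ and $a_x^0a_x^1c_{x-\lambda_x}$, for each row $x$, and
\item the \emph{caps} $b_y^0b_y^1c_{1-y}$ and $b_y^0b_y^1c_{1-y+\mu_y}$, for each column $y$.
\end{itemize}
The $2\times2$ diagram produces the rotation system displayed earlier.

We first check that these triangles form a closed surface. The links of $a_x^\epsilon$ and $b_y^\epsilon$ are the cycles
$$\begin{array}{rl}
a_x^\epsilon. & c_x\quad b_1^\epsilon\quad c_{x-1}\quad b_2^\epsilon\quad\dots\quad b_{\lambda_x}^\epsilon\quad c_{x-\lambda_x}\quad a_x^{1-\epsilon}\\[4pt]
b_y^\epsilon. & c_{1-y}\quad a_1^\epsilon\quad c_{2-y}\quad a_2^\epsilon\quad\dots\quad a_{\mu_y}^\epsilon\quad c_{1-y+\mu_y}\quad b_y^{1-\epsilon}
\end{array}$$
For the link of $c_k$, omit the superscripts and view a cell $(x,y)$ as an edge $a_xb_y$. The pairs of positive integers $(x,y)$ with $x-y\in\{k-1,k\}$ are the edges of the infinite path
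$$a_k,\,b_1,\,a_{k+1},\,b_2,\dotsc\quad(\text{if }k\ge1),\qquad b_{1-k},\,a_1,\,b_{2-k},\,a_2,\dotsc\quad(\text{if }k\le0).$$
Both indices are nondecreasing along this path, and its first edge is a cell of the diagram. Thus the cells that use $c_k$ form a nonempty initial segment $Q_k$.

The path enters a non-initial vertex $a_x$ through $(x,x-k)$ and leaves through $(x,x-k+1)$, so $Q_k$ ends at $a_x$ exactly when $k=x-\lambda_x$. Similarly, it ends at $b_y$ exactly when $k=1-y+\mu_y$. It starts at $a_x$ when $k=x$, and at $b_y$ when $k=1-y$. Hence $c_k$ lies in exactly two caps, one for each end of $Q_k$. Its link consists of two copies of $Q_k$ joined at both ends, which is a cycle. The graph is connected because the first row and the first column of the diagram are full.

Now place the vertices on the stretched curve with $U=4C+\frac32$. A triangle that comes from a cell has sum $4C$ or $4C+2$. Its largest vertex is some $c_k$, which differs from every other vertex by at least 2, so the triangle is free by (F1). In a cap, the two smallest vertices are consecutive integers. For the caps of row $x$, we have
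$$p+2r\ge-2x+2c_{x-C}=4C+2x>U,$$
and for the caps of a column, $p+2r\ge1+2(2C+2)>U$. Thus the caps are free by (F2), and Proposition~\ref{prop-pierce} shows that we have a polyhedron. It has $4(R+C-1+g)+2(R+C)$ triangles, so its genus is $g$ by \eqref{eq-euler}.

For the last statement, let $h=\lceil2\sqrt g\,\rceil$, and take $R=\lfloor h/2\rfloor+1$ and $C=\lceil h/2\rceil+1$. Then $(R-1)(C-1)=\lfloor h^2/4\rfloor\ge g$, and the number of vertices is $3h+6<6\sqrt g+9$.
\end{proof}

\section{Better news: half of the Heawood bound}

The largest genus in Theorem~\ref{thm-all} is about $n^2/36$, where $n$ is the number of vertices. We can do better by merging the roles of the rows and columns, and by omitting most of the vertices $c_k$ that have small degree. Each of these changes requires a small repair.

\begin{theorem}\label{thm-half}
For every $u\ge1$, there is a polyhedron with $n=12u+4$ vertices and genus
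$$6u^2-4u-1=\frac{n^2-16n+24}{24}.$$
Consequently, the largest genus of a polyhedron with $n$ vertices lies between $n^2/24-O(n)$ and $(n-3)(n-4)/12$.
\end{theorem}
\begin{proof}
The vertices are the elements of $M=\{1,\dotsc,8u\}$, together with the \emph{apexes}
$$c_s=24u+8-2s,\qquad 2u-1\le s\le6u+2.$$
The smallest apex is $12u+4$. Call the pairs $\{2t-1,2t\}\subseteq M$ \emph{twins}, and let $P$ be the perfect matching that they form.

For $2u\le s\le6u$, let $I_s$ be the set of all $x\in M$ such that $2s+1-x\in M$. This is an interval made up of $\min(s,8u-s)$ pairs of twins. Define a perfect matching $N_s$ of $M$ by matching $x$ to $2s+1-x$ inside $I_s$, and by using twins outside $I_s$. When $s$ is odd, we make one exception:
\begin{equation}\label{eq-exception}
\{s,s+1\}\text{ and }\{s-1,s+2\}\quad\text{are replaced by}\quad\{s-1,s\}\text{ and }\{s+1,s+2\}.
\end{equation}
Put $N_{2u-1}=N_{6u+1}=P$, and regard $P,N_{2u},\dotsc,N_{6u}$ as a cyclic sequence. For $2u\le s\le6u+1$, we join the apex $c_s$ to every edge of the symmetric difference $Z_s=N_{s-1}\mathbin{\triangle}N_s$.

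Every edge that occurs in these matchings occurs in a single cyclic interval of them, and not in all of them:
\begin{itemize}
\item An edge whose ends are not consecutive lies in just one matching, which is determined by its sum.
\item An edge $\{x,x+1\}$ with $x$ even lies in $N_s$ for $s\in\{x-1,x,x+1\}\cap[2u,6u]$.
\item Because of \eqref{eq-exception}, a pair of twins is missing from $N_s$ exactly when it is contained in $I_s$. The values of $s$ for which this happens form an interval containing $4u$.
\end{itemize}
Hence each such edge lies in exactly two triangles. The link of a vertex $x\in M$ alternates between the successive partners of $x$ and the apexes at which its partner changes, so it is a single cycle.

For $2u<s\le6u$, the link $Z_s$ of $c_s$ is also a cycle. Without the exception, the edges with sums $2s-1$ and $2s+1$ would form the path
$$\dotsc,\ s-3,\ s+2,\ s-1,\ s,\ s+1,\ s-2,\ s+3,\ \dotsc$$
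on $I_{s-1}\cup I_s$. Its two ends are the twins in $I_{s-1}\mathbin{\triangle}I_s$, and the edge between them completes the cycle. When $s$ is odd, the exception shortens the subpath $s+2,s-1,s,s+1$ to a single edge. When $s$ is even, it does the same to $s-1,s,s+1,s-2$.

The links of the two remaining apexes in use, $c_{2u}$ and $c_{6u+1}$, still need attention. Write $c=c_{2u}$, $c'=c_{2u-1}$, and $\bar x=4u+1-x$. The link of $c$ consists of the $u$ disjoint 4-cycles $(2t-1,\,2t,\,\overline{2t},\,\overline{2t-1})$, for $1\le t\le u$. We merge them using $c'$:
\begin{itemize}
\item for $1\le t\le u$, replace the triangle $\{2t-1,2t,c\}$ by $\{2t-1,2t,c'\}$,
\item for $1\le t<u$, add the triangles $\{2t,2t+1,c\}$ and $\{2t,2t+1,c'\}$, and
\item add the triangles $\{1,c,c'\}$ and $\{2u,c,c'\}$.
\end{itemize}
The pairs $\{2t,2t+1\}$ in the second step were not edges before. The links of $c$ and $c'$ are now the cycles
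$$\begin{array}{rl}
c. & c'\quad1\quad\bar1\quad\bar2\quad2\quad3\quad\bar3\quad\bar4\quad4\quad\dots\quad\overline{2u}\quad2u\\[4pt]
c'. & c\quad1\quad2\quad3\quad\dots\quad2u
\end{array}$$
In the link of each $x\le2u$, the edge from $c$ to the twin of $x$ has been subdivided, and no other link has changed. The original complex is symmetric under $x\mapsto8u+1-x$ and $c_s\mapsto c_{8u+1-s}$, so the mirror image of this repair handles $c_{6u+1}$ using $c_{6u+2}$. After both repairs, every link is a cycle. The graph is connected because all consecutive pairs in $M$ are edges.

Place the vertices on the stretched curve with $U=24u+8+\frac12$. Any apex $c_s$ satisfies $1+2c_s>U$, so the triangles that contain two consecutive elements of $M$ are free by (F2). The other triangles with two vertices in $M$ have sum $24u+8\pm1$, and they are free by (F1).

This leaves the four triangles that contain two apexes, to which (F3) applies. A pair $x<y$ that pierces one of them satisfies $x+y<U-(12u+4)$, so it lies in $M$. Its elements are not consecutive, since $x<p<y$. Moreover, $x+y<U-c_{2u}=4u+\frac12$ for the first repair, and $x+y>U-c_{6u+1}=12u+\frac52$ for the second. Every edge in $M$ with nonconsecutive ends has its sum in $[4u+1,12u+1]$, so the pair is not an edge. By Proposition~\ref{prop-pierce}, we have a polyhedron.

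Finally, we count the triangles. There are
$$\sum_{s=2u}^{6u}\min(s,8u-s)=12u^2+2u$$
pairs in $M$ with an odd sum in $[4u+1,12u+1]$. The exception removes two of them for each of the $2u$ odd values of $s$, and the pairs that it inserts have already been counted. Adding the $4u$ pairs of twins brings us back to $12u^2+2u$ edges, and hence $24u^2+4u$ triangles. Each repair adds $2u$ more, for a total of $24u^2+8u$. By \eqref{eq-euler}, the genus is $6u^2-4u-1$.

For other values of $n$, we add at most 11 vertices by erecting low pyramids on faces, which does not change the genus.
\end{proof}

\section{The best news: almost disjoint triangles}

When the triangles do not have to close up, we can use both thresholds, and the leading constant becomes optimal.

\begin{theorem}\label{thm-kalai}
For $n\ge5$, the set of all triples in $\{1,\dotsc,n\}$ whose sum is congruent to $0$ or $1$ modulo $n$ can be realized in $\mathbb{R}^3$. In particular, the maximum number of pairwise almost disjoint triangles on $n$ points satisfies
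$$\left\lfloor\frac{n(n-3)}{6}\right\rfloor+1\le f(n)\le\frac{n(n-1)}{6}.$$
\end{theorem}
\begin{proof}
Use the stretched curve with $V=\{1,\dotsc,n\}$, $L=n+\frac12$, and $U=2n+\frac12$, so that $U-L=n>W$. The possible sums are $n$, $n+1$, $2n$, and $2n+1$. The last two exceed $L+W=2n-\frac12$ and differ from $U$ by $\frac12$, so those triples are free by (F1).

Replacing $V$ by $-V$ and $(L,U)$ by $(-U,-L)$ gives a congruent point set: the first coordinate is negated and the other two are exchanged. The negated sums $-n$ and $-n-1$ exceed $-U+W=-n-\frac32$ and differ from $-L$ by $\frac12$. Thus (F1) shows that the triples with sum $n$ or $n+1$ are free as well, and Proposition~\ref{prop-pierce} gives the realization.

Two distinct triples with sum $0$ modulo $n$ share at most one vertex, so they are almost disjoint in this realization. Of the $n^2$ ordered triples of residues with sum $0$, exactly $3n-2\gcd(3,n)$ have a repeated entry. The number of triangles is therefore
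$$\frac{n^2-3n+2\gcd(3,n)}{6}=\left\lfloor\frac{n(n-3)}{6}\right\rfloor+1.$$
The upper bound holds because almost disjoint triangles cannot share an edge.
\end{proof}

\section{Concluding Remarks}

We showed that requiring flat faces in $\mathbb{R}^3$ costs only a constant factor, both in the genus that $n$ vertices can carry and in the number of vertices that a given genus needs. We did not determine these constants. In particular, we do not know whether polyhedra can approach the Heawood bound, or whether any complete graph other than $K_4$ and $K_7$ is the graph of a polyhedron. The same question is open for the large octahedral graphs and Hamiltonian cycle complements that are embedded in~\cite{Sun}.

Theorem~\ref{thm-kalai} limits the ways in which one could prove a negative answer. In that complex, every pair of vertices lies in at most two triangles, and all but at most $2n$ pairs lie in exactly two. Thus the number of triangles is $n^2/3-O(n)$, just as in a triangular embedding of $K_n$. Any improvement to the leading term of the Heawood bound for polyhedra must use the fact that the links close up into cycles.

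Our coordinates are rational, but they have $\Theta(n\log n)$ digits. It would be interesting to know how large the genus can be when the vertices lie in a grid whose size is polynomial in $n$.

\end{document}
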